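\documentclass[a4paper,11pt]{article}
\usepackage{amsmath, amssymb, amsthm}

\begin{document}

\def\Aut{{\rm Aut}} \def\Out{{\rm Out}} \def\Inn{{\rm Inn}}
\def\Ker{{\rm Ker}\,} \def\nul{{\rm null}}
\def\II{{\mathcal I}} \def\UU{{\mathcal U}} \def\NN{{\mathcal N}}
\def\DD{{\mathcal D}}
\def\Z{{\mathbb Z}} \def\Q{{\mathbb Q}} \def\F{{\mathbb F}}
\def\p{\bigskip\noindent}

\title{\bf Residual $p$ properties of outer automorphism groups and limit groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Let $G$ be a finitely presented group with positive first $L^2$-Betti number, for example a group of
deficiency at least two. We prove that, if $G$ is residually $p$, then so is the group of outer
automorphisms acting trivially on $H_1(G,\F_p)$. Likewise, if $G$ is residually finite, then so is
$\Out(G)$, and, if $G$ is residually torsion-free nilpotent, then so is its Torelli group. For free groups
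and surface groups these are theorems of Paris, Grossman, and Bass and Lubotzky. No separability of
conjugacy classes is assumed: we show instead that $G$ is its own normalizer in its completion. We also use
$L^2$-cocycles to prove that all limit groups are conjugacy $p$-separable for every prime $p$.
\end{abstract}


\section{Introduction}

Fix a prime $p$. A group is {\it residually finite}, {\it residually $p$}, or {\it residually torsion-free
nilpotent} if each of its non-trivial elements survives in a quotient which is, respectively, finite, a
finite $p$-group, or torsion-free nilpotent. It is {\it conjugacy $p$-separable} if non-conjugate elements
always remain non-conjugate in some quotient which is a finite $p$-group. Inside $\Out(G)$ we consider the
subgroup $\II_p(G)$ which acts trivially on $H_1(G,\F_p)$, and the {\it Torelli group} $\II(G)$, which acts
trivially on $H_1(G,\Q)$. The first one has finite index when $G$ is finitely generated.

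\p
The three residual properties above pass easily from a finitely generated group to the corresponding groups
of automorphisms. The difficulty is to divide by the inner automorphisms. For mapping class groups and for
$\Out(F_n)$ this is achieved by the following.

\p
{\bf Theorem 1.1} (Grossman \cite{Gro}, Paris \cite{Par}, Bass and Lubotzky \cite{BaLu}). {\it Let $G$ be a
finitely generated free group or the fundamental group of a closed orientable surface. Then $\Out(G)$ is
residually finite, $\II_p(G)$ is residually $p$, and $\II(G)$ is residually torsion-free nilpotent.}

\p
Grossman and Paris use two facts: the conjugacy classes of $G$ are separated in the relevant quotients, and
an automorphism which preserves every conjugacy class is inner. Versions of this method have since been
applied to right-angled Artin groups \cite{Toi}, to virtually compact special groups and $3$-manifold groups
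\cite{AMS}, and to free-by-cyclic groups \cite{DHKT}. Groups with infinitely many ends and relatively
hyperbolic groups are treated, by means of their splittings, in \cite{MiOs} and \cite{LeMi}.

\p
We show that all three conclusions of Theorem 1.1 follow from one numerical hypothesis. We write
$b_k^{(2)}(G)$ for the $k$-th $L^2$-Betti number of $G$.

\p
{\bf Theorem 1.2.} {\it Let $G$ be a finitely presented group with $b_1^{(2)}(G)>0$.
\begin{enumerate}
\item If $G$ is residually finite, then $\Out(G)$ is residually finite.
\item If $G$ is residually $p$, then $\II_p(G)$ is residually $p$.
\item If $G$ is residually torsion-free nilpotent, then $\II(G)$ is residually torsion-free nilpotent.
\end{enumerate}}

\p
{\bf Remark.} We have $b_1^{(2)}(G)>0$ whenever $G$ has a presentation with at least two more generators
than relators, and also when $G$ is a non-cyclic one-relator group with torsion \cite{DiLi}. The hypothesis
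cannot be dropped. For a prime $q\ne p$, the group
$\langle a,b,c \mid [a,b]=c^q,\ c \text{ central}\rangle$ is torsion-free nilpotent, while the automorphism
$a\mapsto ac$ defines an element of order $q$ in both $\II_p(G)$ and $\II(G)$. Moreover, by \cite{Wis},
every finitely presented group embeds in the outer automorphism group of some finitely generated residually
finite group.

\p
{\bf Corollary 1.3.} {\it Let $G$ be a finitely presented group with $b_1^{(2)}(G)>0$. If $G$ is virtually
residually $p$, then so is $\Out(G)$. In particular, if $G$ is linear in characteristic zero, then $\Out(G)$
is virtually residually $p$ for all but finitely many $p$, and is virtually torsion-free.}

\p
The first two parts of Theorem 1.2 come from a statement about completions, which is valid in every degree.
Let $\hat G$ be either the profinite or the pro-$p$ completion of $G$. We say that $G$ is {\it good in degree
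$k$} for this completion if the restriction map from continuous cohomology
\[
H^k(U,\Z/p^a\Z)\longrightarrow H^k(G\cap U,\Z/p^a\Z)
\]
is onto for all $a\ge1$ and all open normal subgroups $U$ of $\hat G$. Every group is good in degree $1$,
since $U$ is the completion of $G\cap U$.

\p
{\bf Theorem 1.4.} {\it Let $k\ge1$, and let $G$ be a group of type $F_{k+1}$ which embeds in $\hat G$ and is
good in degree $k$. If $b_k^{(2)}(G)>0$, then $G$ is its own normalizer in $\hat G$. Consequently, $\Out(G)$
embeds in $\Out(\hat G)$.}

\p
{\bf Corollary 1.5.} {\it Let $G$ be a residually finite group which is good in the sense of Serre and has a
finite classifying space of non-zero Euler characteristic. Then $\Out(G)$ is residually finite. This applies
to every iterated extension of finitely generated non-abelian free groups and hyperbolic surface groups.}

\p
The last class contains the fundamental groups of all surface bundles with base and fiber of genus at least
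two. It also contains Miller's free-by-free groups with unsolvable conjugacy problem \cite{Mil}. These are
not conjugacy separable, so Grossman's criterion does not apply to them.

\p
The proof of Theorem 1.4, given in Section 2, is short. It rests on the observation of Bridson, Conder and
Reid \cite{BCR}, \cite{BrRe} that L\"uck's approximation theorem bounds from below the first $L^2$-Betti
number of a dense subgroup of $\hat G$. We have not seen it applied to outer automorphisms. Section 3
carries the argument over to Malcev completions and proves Theorem 1.2(3).

\p
We then turn to conjugacy. The main technical result of \cite{Par} is that orientable surface groups are
conjugacy $p$-separable. These groups are examples of {\it limit groups}, that is, of finitely generated
groups in which each finite subset is mapped injectively by some homomorphism to a free group. Sections 4 and
5 are devoted to the following.

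\p
{\bf Theorem 1.6.} {\it Every limit group is conjugacy $p$-separable.}

\p
Conjugacy separability of limit groups with respect to all finite quotients is due to Chagas and Zalesskii
\cite{ChZa}. Theorem 1.6 does not reduce to the case of free groups, because Louder and Touikan \cite{LoTo}
found limit groups whose conjugacy classes are not separated by free quotients. Our proof uses a pro-$p$
tree, in the manner of \cite{RSZ}. The separability of products of abelian subgroups, on which this method
depends, is obtained from $L^2$-cocycles.

\p
For mapping class groups and $\Out(F_n)$ themselves we only obtain new proofs of known results. In
particular, nothing here settles the linearity of mapping class groups or their congruence subgroup problem.


\section{Outer automorphism groups and $L^2$-Betti numbers}

We first collect the facts about $L^2$-invariants that we need; see \cite{Luc2}, Chapters 6 to 8. For a group
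$K$, let $\NN K\subset \ell^2K$ be its von Neumann algebra, and let $\UU K$ be the algebra of affiliated
operators. The ring $\UU K$ is von Neumann regular, and is the Ore localization of $\NN K$ at its non-zero
divisors. If $w\in K$ has infinite order, then $1-w$ is invertible in $\UU K$.

\p
Let $A$ be a finite matrix over $\Z K$, acting on columns with entries in $\UU K$. Its kernel and image are
finitely generated projective right $\UU K$-modules. The von Neumann dimension of such modules is additive,
and it vanishes only for the zero module. We denote by $\nul_K(A)$ the dimension of the kernel. If $L\le K$,
then $\UU L\subset\UU K$, and $\nul_L$ and $\nul_K$ agree on matrices over $\Z L$. Given a homomorphism
$K\to Q$, we write $\nul_Q(A)$ for the nullity of the image of $A$. For finite $Q$ this is the ordinary
nullity over any field of characteristic zero, divided by $|Q|$.

\p
A {\it cocycle} of $K$ with values in a left $K$-module $W$ is a map $c:K\to W$ such that
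$c(xy)=c(x)+xc(y)$. If $J$ is the Fox Jacobian of a finite presentation of $K$, then the group $Z^1(K,W)$ of
cocycles is the kernel of $J$ acting on columns with entries in $W$. For infinite $K$ we have
$\nul_K(J)=b_1^{(2)}(K)+1$.

\p
{\bf Theorem 2.1} (L\"uck \cite{Luc1}; for this form see \cite{ElSz}, \cite{Jai1}). {\it Let $K$ be a
finitely generated group, and let $K\to Q_i$ be homomorphisms to residually finite groups such that each
non-trivial element of $K$ has non-trivial image for all large $i$. Then $\nul_{Q_i}(A)$ tends to $\nul_K(A)$
for every matrix $A$ over $\Z K$. In particular, if $K$ is of type $F_{k+1}$ and $\{K_i\}$ is a descending
chain of finite index normal subgroups with trivial intersection, then
$b_k^{(2)}(K)=\lim b_k(K_i)/[K:K_i]$.}
\qed

\p
{\bf Lemma 2.2.} {\it Let $G$ be a normal subgroup of $K$ with $K/G$ cyclic, and assume that $G$ is of type
$F_{k+1}$. If $b_k^{(2)}(K)\ge b_k^{(2)}(G)>0$, then $K=G$.}

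\p
{\bf Proof.} Passing to a subgroup of index $m$ multiplies $b_k^{(2)}$ by $m$. This proves the lemma if $K/G$
is finite. Suppose $K=G\rtimes\Z$. The subgroup $G\rtimes m\Z$ has a mapping torus as a classifying space,
with a number of $k$-cells which is finite and independent of $m$. So $m\,b_k^{(2)}(K)$ is bounded, and
$b_k^{(2)}(K)=0$, contrary to the hypothesis.
\qed

\p
{\bf Proof of Theorem 1.4.} Let $g\in\hat G$ normalize $G$, and let $K$ be the abstract subgroup generated by
$G$ and $g$. Then $G$ is normal in $K$ with cyclic quotient, so $K$ is of type $F_{k+1}$. Choose a descending
chain $\{U_i\}$ of open normal subgroups of $\hat G$ with trivial intersection, and set $G_i=G\cap U_i$ and
$K_i=K\cap U_i$. Both $G$ and $K$ are dense, hence $[G:G_i]=[K:K_i]$.

\p
The composition
\[
H^k(U_i,\Z/p^a\Z)\longrightarrow H^k(K_i,\Z/p^a\Z)\longrightarrow H^k(G_i,\Z/p^a\Z)
\]
is onto, so the second map is onto. Fix $i$ and let $a$ tend to infinity. By the universal coefficient
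theorem, the last two groups have orders $p^{a\,b_k(K_i)+O(1)}$ and $p^{a\,b_k(G_i)+O(1)}$. It follows that
$b_k(K_i)\ge b_k(G_i)$. Theorem 2.1 now gives $b_k^{(2)}(K)\ge b_k^{(2)}(G)$, and Lemma 2.2 gives $g\in G$.

\p
An automorphism of $G$ which becomes inner in $\hat G$ is the conjugation by an element of the normalizer of
$G$. So it is inner.
\qed

\p
{\bf Proof of Theorem 1.2, Parts (1) and (2).} By Theorem 1.4 with $k=1$, the group $\Out(G)$ embeds in
$\Out(\hat G)$. The automorphism group of a finitely generated profinite group is profinite. For a finitely
generated pro-$p$ group, the automorphisms acting trivially on the Frattini quotient form a pro-$p$ group
(see \cite{DDMS}, Chapter 5), and for the pro-$p$ completion of $G$ this quotient is $H_1(G,\F_p)$. In both
cases $\Inn(\hat G)$ is compact, hence closed. So $\Out(G)$ embeds in a profinite group in Part (1), and
$\II_p(G)$ embeds in a pro-$p$ group in Part (2).
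\qed

\p
{\bf Proof of Corollary 1.3.} The elements of $G$ with finitely many conjugates form an amenable normal
subgroup. This subgroup is finite, because an infinite amenable normal subgroup forces all the $L^2$-Betti
numbers to vanish. Choose a characteristic, residually $p$ subgroup $H$ of finite index which meets it
trivially. Then $H$ has trivial center, and $\II_p(H)$ is residually $p$ by Theorem 1.2.

\p
Let $A$ be the finite index subgroup of $\Aut(G)$ which acts trivially on $G/H$ and on $H_1(H,\F_p)$, and let
$B\le A$ consist of the conjugations by elements of $H$. If $\alpha\in A$ is the identity on $H$, then, for
all $x\in G$, the element $x^{-1}\alpha(x)$ lies in $H$ and centralizes $H$, so $\alpha$ is the identity.
Hence $A/B$ embeds in $\II_p(H)$ and is residually $p$. The map $A/B\to\Out(G)$ has finite kernel and its
image has finite index. It is therefore injective on a finite index subgroup, which proves the first
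assertion.

\p
For the second one, a finitely generated linear group in characteristic zero is virtually residually $p$ for
all but finitely many $p$ \cite{Pla}, and a group which is residually $p$ for two different primes is
torsion-free.
\qed

\p
{\bf Proof of Corollary 1.5.} We may assume that $G$ is infinite. The Euler characteristic is the alternating
sum of the $L^2$-Betti numbers, so $b_k^{(2)}(G)>0$ for some $k\ge1$. Goodness in the sense of Serre passes to
finite index subgroups, so $G$ is good in degree $k$ for the profinite completion, and Theorem 1.4 applies.
An iterated extension as in the statement is good and residually finite (see \cite{Ser}, I.2.6), and its
Euler characteristic is the product of those of the factors.
\qed


\section{Torelli groups of residually torsion-free nilpotent groups}

Throughout this section $G$ is a finitely presented, residually torsion-free nilpotent group with
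$b_1^{(2)}(G)>0$. Let $M_n$ be the rational Malcev completion of the largest torsion-free nilpotent quotient
of $G$ of class at most $n$, and let $M=\varprojlim M_n$. Then $G$ embeds in $M$. Every homomorphism from $G$
to a uniquely divisible nilpotent group extends in a unique way to a homomorphism of $M$ which factors
through some $M_n$.

\p
{\bf Proposition 3.1.} {\it The group $G$ is its own normalizer in $M$.}

\p
{\bf Proof.} Let $g\in M$ normalize $G$, and let $K=\langle G,g\rangle$. This group is finitely presented. Let
$J_G$ and $J_K$ be Fox Jacobians of finite presentations of $G$ and $K$, and let $K_n$ be the image of $K$ in
$M_n$.

\p
Fix $n$. Let $R$ be the completion of the enveloping algebra of the Lie algebra of $M_n$, and let $I$ be its
augmentation ideal. The group $M_n$ is the group of group-like elements of $R$, and $\Q K_n$ embeds in $R$.
The graded ring of $R$ is the enveloping algebra of a finite dimensional Lie algebra, so $R$ is a Noetherian
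domain (see \cite{Qui}, Appendix A). Let $\DD$ be its division ring of fractions.

\p
{\bf Claim 1.} {\it The restriction $Z^1(K,R)\to Z^1(G,R)$ is onto.}

\p
{\bf Proof of Claim 1.} A cocycle of $G$ defines, for each $j$, a homomorphism $G\to(R/I^j)\rtimes M_n$. The
target is nilpotent and uniquely divisible, so this homomorphism extends to $M$. By uniqueness, the
extensions are compatible as $j$ varies, and their second component is the projection $M\to M_n$. Their first
components therefore define a cocycle $M\to R$, which we restrict to $K$.

\p
{\bf Claim 2.} {\it $\nul_{K_n}(J_K)\ge\nul_{K_n}(J_G)$.}

\p
{\bf Proof of Claim 2.} The map of Claim 1 is a map of right $R$-modules, and $\DD$ is flat over $R$. So the
nullity of $J_K$ over $\DD$ is at least that of $J_G$. Since $K_n$ is torsion-free nilpotent, $\nul_{K_n}$ is
the nullity over the division ring of fractions of $\Q K_n$ (see \cite{Lin}). This is a division subring of
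$\DD$, so the two nullities agree.

\p
Let $n$ tend to infinity. By Claim 2 and Theorem 2.1,
\[
b_1^{(2)}(K)+1=\nul_K(J_K)\ge\nul_K(J_G)=b_1^{(2)}(G)+1\,.
\]
We conclude by Lemma 2.2 that $K=G$.
\qed

\p
{\bf Proof of Theorem 1.2, Part (3).} The automorphisms of $M_n$ which act trivially on $M_1=H_1(G,\Q)$ form
the group of rational points of a unipotent algebraic group. Its quotient $O_n$ by the inner automorphisms is
of the same kind, hence is torsion-free nilpotent. It suffices to show that $\II(G)\to\prod_nO_n$ is
injective.

\p
Let $\alpha\in\Aut(G)$ be inner on every $M_n$, and let $X_n\subset M_n$ be the set of the elements which
induce $\alpha$. This is a coset of the center of $M_n$, which is a finite dimensional rational vector space.
For $m\ge n$, the images of the sets $X_m$ in $X_n$ form a decreasing sequence of non-empty affine subspaces,
so this sequence is eventually constant. It follows that $\varprojlim X_n$ contains an element $g$. The
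conjugation by $g$ coincides with $\alpha$ on $G$, so $g\in G$ by Proposition 3.1.
\qed


\section{Conjugacy $p$-separability of limit groups}

From now on $\hat L$ denotes the pro-$p$ completion of a limit group $L$, and a bar denotes the closure in
$\hat L$.

\p
A limit group is residually $p$ and residually torsion-free nilpotent, and its finitely generated subgroups
are limit groups. Its maximal abelian subgroups are the centralizers of its non-trivial elements. They are
malnormal, and two distinct ones intersect trivially. In particular, $L\cap\bar D=D$ if $D$ is maximal
abelian. We also use the following structure theorem.

\p
{\bf Theorem 4.1} (Kharlampovich and Myasnikov \cite{KhMy}). {\it A limit group is finitely presented, and
its abelian subgroups are finitely generated. It embeds in the last term of a sequence of limit groups
$E_0\le E_1\le\cdots\le E_n$, where $E_0$ is a non-abelian free group and
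$E_{i+1}=E_i\ast_{C_i}(C_i\times\Z)$ for some maximal abelian subgroup $C_i$ of $E_i$.}
\qed

\p
Theorem 1.6 will be deduced from a stronger statement, which is better suited to induction.

\p
{\bf Theorem 4.2.} {\it Let $D_0$ and $D$ be maximal abelian subgroups of a limit group $L$, and let
$g\in\hat L$. If $g\bar D_0g^{-1}\cap\bar D\ne\{1\}$, then there exists $h\in L$ such that $hD_0h^{-1}=D$ and
$g\in\bar Dh$.}

\p
The $L^2$-theory enters through the next lemma, whose proof is postponed to Section 5.

\p
{\bf Lemma 4.3.} {\it Let $D_1,\dots,D_k$ be maximal abelian subgroups of a limit group $L$, where $k\ge2$ and
$D_1\ne D_2$, and let $d_i\in\bar D_i$. If $d_1\cdots d_k\in L$, then either $d_1\in L$, or
$d_2\cdots d_j\in L$ for some $j$ with $2\le j\le k-1$.}

\p
Note that for $k=2$ the conclusion is that $d_1$ and $d_2$ both lie in $L$.

\p
{\bf Proof of Theorem 4.2.} We argue by induction on an integer $n$ such that $L\le E_n$. The statement is
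trivial for abelian groups. If $n=0$, then $L$ is free, and we let $T$ be a Cayley tree of $L$.

\p
Suppose $n\ge1$, and let $L$ act on the Bass--Serre tree of $E_n=E_{n-1}\ast_C(C\times\Z)$. We call a vertex
{\it white} or {\it black} according as its stabilizer in $E_n$ is conjugate to $E_{n-1}$ or to $C\times\Z$,
and we orient the edges from black to white. If $L$ fixes a vertex, then the theorem holds for $L$, either by
induction or because $L$ is abelian. Otherwise, let $T$ be the minimal $L$-invariant subtree. The graph
$L\backslash T$ is finite. The edge stabilizers $L_e$ are abelian, hence finitely generated, and so the vertex
stabilizers $L_x$ are finitely generated too. Moreover:
\begin{itemize}
\item[(a)] All the stabilizers are closed in the pro-$p$ topology of $L$. Indeed, $E_{n-1}$ is a retract of
the residually $p$ group $E_n$, the subgroup $C\times\Z$ is a centralizer, and $C$ is their intersection.
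\item[(b)] If $x$ is white, then the theorem holds for $L_x$ by induction. The non-trivial stabilizers of
edges at $x$ are maximal abelian in $L_x$, and the stabilizers of two distinct edges at $x$ intersect
trivially. This is because $C$ is maximal abelian and malnormal in $E_{n-1}$.
\item[(c)] A maximal abelian subgroup of $L$ either fixes a vertex, or is infinite cyclic and acts freely.
Indeed, by (b), the fixed set of a non-trivial element has diameter at most $2$, so, if it is not empty,
then the centralizer of the element fixes a vertex.
\end{itemize}
We call the subgroup {\it elliptic} in the first case of (c), and {\it hyperbolic} in the second. For $n=0$,
Property (a) holds as well, and all the maximal abelian subgroups are hyperbolic.

\p
{\bf Step 1.} {\it The closure $\bar L_x$ of a vertex stabilizer is its pro-$p$ completion.}

\p
An abelian subgroup of $L$ has finite rank, so it embeds in a torsion-free nilpotent quotient of $L$. A
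finitely generated nilpotent group induces the full pro-$p$ topology on each of its subgroups. Hence $L$
induces the full pro-$p$ topology on each $L_e$.

\p
Let $N$ be a normal subgroup of $p$-power index in $L$, and let $\xi:N_x\to\Z/p\Z$ be a homomorphism. There
are finitely many orbits of edges, so there is a normal subgroup $N'\le N$ of $p$-power index in $L$ such
that $N'_e\subset(N_e)^p$ for every edge $e$. Then $\xi$ vanishes on $N'_e$ for all the edges $e$ at $x$. Its
restriction to $N'_x$ therefore extends to $N'$: we send the other vertex groups of the graph of groups
$N'\backslash T$, and the stable letters, to zero. So $\Ker\xi$ is open in the topology induced by $L$.

\p
A normal subgroup of $p$-power index in $L_x$ is reached by a chain of subgroups, each normal of index $p$ in
the previous one. Applying the above along this chain, we see that it is open in the induced topology.

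\p
{\bf Step 2.} {\it We construct a pro-$p$ tree.}

\p
Let $S=\varprojlim N\backslash T$, where $N$ ranges over the normal subgroups of $p$-power index in $L$. This
is a profinite graph, with compact vertex set $V$ and compact edge set $E$, on which $\hat L$ acts with
quotient $L\backslash T$. By (a), $T$ embeds in $S$. The stabilizer of a vertex or an edge $\sigma$ of $T$ is
$\bar L_\sigma$. The edges of $S$ at a vertex $x$ of $T$ are the $\bar L_x$-translates of the edges of $T$ at
$x$.

\p
The group $H_1(N\backslash T,\Z)$ is naturally a quotient of $N$. So, if $N'\subset[N,N]N^{p^a}$, then the
image of $H_1(N'\backslash T,\Z)$ in it is divisible by $p^a$. Thus
$\varprojlim H_1(N\backslash T,\Z_p)=0$, and the chain complexes of the graphs $N\backslash T$ yield in the
limit an exact sequence
\[
0\longrightarrow\Z_p[[E]]\longrightarrow\Z_p[[V]]\longrightarrow\Z_p\longrightarrow0\,.
\]
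In other words, $S$ is a pro-$p$ tree. We view the elements of $\Z_p[[E]]$ as measures on $E$. For
$x,y\in V$, we denote by $[x,y]$ the unique one with boundary $y-x$. It depends continuously on $x$ and $y$.
By \cite{RiZa}, Theorem 3.7, the fixed set of an element of $\hat L$ is empty or is a pro-$p$ subtree. Hence
an element which fixes $x$ and $y$ fixes every edge in the support of $[x,y]$.

\p
{\bf Step 3.} {\it Let $D$ be hyperbolic, let $z\in\bar D\setminus\{1\}$, and let $y\in V$. Then the support
of $[y,zy]$ meets $\bar D\cdot T$. In particular, $z$ fixes no vertex of $S$.}

\p
Write $D=\langle v\rangle$ and $z=v^\lambda$, with $\lambda\in\Z_p\setminus\{0\}$. Let
$\pi:\Z_p[[E]]\to\Z_p[[\bar D\backslash E]]$ be the projection. Since
\[
[y',zy']-[y,zy]=(z-1)[y,y']\quad\text{and}\quad[y,zz'y]=[y,zy]+z[y,z'y]\,,
\]
the measure $\pi[y,zy]$ is independent of $y$, and is a continuous homomorphism in $z$. Taking $y$ on the
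axis of $v$ in $T$, we obtain
\[
\pi[y,zy]=\lambda\,(\pm\pi(e_1)\pm\cdots\pm\pi(e_l))\,,
\]
where $e_1,\dots,e_l$ are the edges of a fundamental segment of the axis. It remains to check that these
edges lie in distinct $\bar D$-orbits.

\p
Suppose $de_i=e_j$ with $d\in\bar D$. Then $dc\in L$ for some $c\in\bar L_{e_i}$. If $L_{e_i}$ is trivial,
then $d\in L$. Otherwise, the maximal abelian subgroup containing $L_{e_i}$ is elliptic, so it differs from
$D$, and Lemma 4.3 again gives $d\in L$. So $d\in D$, and $i=j$.

\p
We now take $D_0$, $D$ and $g$ as in the theorem, and we choose $u\in\bar D_0\setminus\{1\}$ such that
$gug^{-1}\in\bar D$. By Step 3, the subgroups $D_0$ and $D$ are both hyperbolic or both elliptic.

\p
{\bf Step 4.} {\it We treat the case where $D_0$ and $D$ are hyperbolic.}

\p
Let $w$ generate $D_0$, and let $x$ be a vertex of $T$. By continuity, $[x,ux]$ is supported on the
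$\bar D_0$-translates of the finitely many edges between $x$ and $wx$. By Step 3, the support of
$g[x,ux]=[gx,(gug^{-1})gx]$ meets $\bar D\cdot T$. So there are an edge $e$ of $T$ and elements
$d_0\in\bar D_0$, $d\in\bar D$, $f\in L$, $c\in\bar L_e$ such that
\[
gd_0=dfc\,.
\]
The element $z=cuc^{-1}$ lies in the closure of $f^{-1}Df$.

\p
Let us show that $c\in L$. We may assume that $L_e\ne\{1\}$. Let $D_1$ be the maximal abelian subgroup which
contains $L_e$. It is elliptic, so $D_1\ne D_0$. Lemma 4.3, applied to
$c\cdot u\cdot c^{-1}\cdot z^{-1}=1$, shows that one of $c$, $u$, $uc^{-1}$ lies in $L$. If $uc^{-1}\in L$,
then $c\in L$ by Lemma 4.3 with $k=2$. If $u\in L$, then $u\in D_0\setminus D_1$, so $uD_1u^{-1}\ne D_1$. In
that case we apply Lemma 4.3 to
\[
c\cdot(uc^{-1}u^{-1})\cdot(uz^{-1}u^{-1})=u^{-1}\,,
\]
and we find that $c$ or $uc^{-1}u^{-1}$ lies in $L$. So $c\in L$ in all cases.

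\p
Set $h=fc\in L$. The non-trivial element $u'=huh^{-1}$ lies in the closures of both $hD_0h^{-1}$ and $D$. If
these two subgroups were distinct, then Lemma 4.3 applied to $u'\cdot u'^{-1}=1$ would give $u'\in L$, hence
$u'\in hD_0h^{-1}\cap D=\{1\}$. So $hD_0h^{-1}=D$, and $g=dhd_0^{-1}\in\bar Dh$.

\p
{\bf Conclusion of Step 4.} The theorem holds for $n=0$. It remains to consider elliptic subgroups when
$n\ge1$.

\p
{\bf Step 5.} {\it Let $z\in\hat L\setminus\{1\}$. Then $z$ fixes at most one black vertex of $S$. If $z$
fixes a white vertex $x$ and some other vertex, then it fixes an edge at $x$.}

\p
We first show that $z$ fixes at most one edge at each white vertex. After a translation, we may assume that
the vertex is a vertex $x$ of $T$, and that two fixed edges are $e$ and $ae'$, where $e,e'$ are edges of $T$
at $x$ and $a\in\bar L_x$. Then $a\bar L_{e'}a^{-1}\cap\bar L_e\ne\{1\}$. By Step 1 and (b), we have
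$a\in\bar L_eh$ for some $h\in L_x$ with $hL_{e'}h^{-1}=L_e$. Using (b) again, we get $he'=e$, and therefore
$ae'=e$.

\p
So the map $\tau$ which sends an edge to its white end is injective on the compact set of the edges fixed by
$z$. Hence $\tau_*$ is injective on the measures supported on this set. Let $x,y$ be two vertices fixed by
$z$. Then $\tau_*[x,y]$ is the part of $y-x$ carried by the white vertices. If $x$ and $y$ are black, this
part is zero, so $[x,y]=0$ and $x=y$. If $x$ is white and $y\ne x$, then $x$ is in the support of
$\tau_*[x,y]$, so it is the end of a fixed edge.

\p
{\bf Step 6.} {\it We treat the case where $D_0$ and $D$ are elliptic.}

\p
Choose vertices $x$ and $x'$ of $T$ fixed by $D_0$ and by $D$, respectively, each of them black whenever this
is possible. Then $u$ fixes $x$ and $g^{-1}x'$. We claim that these two vertices are equal.

\p
If both are black, this is Step 5. Suppose that $x$ is white and that $u$ fixes another vertex. By Step 5,
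$u$ fixes an edge $ae$, where $e$ is an edge of $T$ at $x$ and $a\in\bar L_x$. The theorem for $L_x$ then
shows that $D_0$ is conjugate to $L_e$ in $L_x$. So $D_0$ fixes a black vertex of $T$, contrary to the choice
of $x$. The case where $x'$ is white is symmetric, and the claim is proved.

\p
Since $gx=x'$, there exists $f\in L$ such that $fx=x'$ and $f^{-1}g\in\bar L_x$. The subgroups $D_0$ and
$f^{-1}Df$ are maximal abelian in $L_x$. The theorem holds for $L_x$, by induction if $x$ is white, and
trivially if $x$ is black. By Step 1 we may apply it to $f^{-1}g$. We obtain $h'\in L_x$ such that
$h'D_0h'^{-1}=f^{-1}Df$ and $f^{-1}g\in f^{-1}\bar Dfh'$. The element $h=fh'$ has the required properties.
\qed

\p
{\bf Proof of Theorem 1.6.} Let $u,v\in L$ be conjugate in every quotient of $L$ which is a finite $p$-group.
By compactness, $v=gug^{-1}$ for some $g\in\hat L$. We may assume that $u$ and $v$ are non-trivial. Let $D_0$
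and $D$ be their centralizers. By Theorem 4.2, $g=dh$ with $d\in\bar D$ and $h\in L$. Then
$huh^{-1}=d^{-1}vd=v$.
\qed


\section{A lemma on products of abelian subgroups}

It remains to prove Lemma 4.3. Cocycles with values in affiliated operators were used to study subgroups by
Peterson and Thom \cite{PeTh}. Jaikin-Zapirain \cite{Jai2} used related rank arguments to embed extensions of
centralizers in free pro-$p$ groups.

\p
Let $L$ be a limit group, and let $J$ be the Fox Jacobian of a finite presentation of $L$. We need three
preliminary results.

\p
{\bf Lemma 5.1.} {\it Let $L\le K$, and let $q_1,\dots,q_r\in K$ be such that the cosets $q_iL$ are distinct.
If $a_1,\dots,a_r\in\UU L$ and $\sum q_ia_i=0$ in $\UU K$, then all the $a_i$ are zero.}

\p
{\bf Proof.} Choose a non-zero divisor $s\in\NN L$ such that $a_is\in\NN L$ for all $i$. The vectors
$q_ia_is\in\ell^2K$ have disjoint supports and their sum is zero. So $a_is=0$, and $a_i=0$.
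\qed

\p
{\bf Lemma 5.2.} {\it Let $H$ be a group presented by adding finitely many generators and relators to the
presentation of $L$. Suppose that the inclusion $L\to\hat L$ extends to a homomorphism $H\to\hat L$, with
image $K$. Then every cocycle $L\to\UU K$ extends to a cocycle $H\to\UU K$.}

\p
{\bf Proof.} Let $A$ be the Fox Jacobian of $H$, and let $A'$ be the submatrix formed by the columns of the new
generators. For any coefficients, the restriction of cocycles is a map $\Ker A\to\Ker J$ with kernel
$\Ker A'$. So we have to prove that
\[
\nul_K(A)-\nul_K(A')=\nul_K(J)\,.
\]
By Theorem 2.1, it is enough to prove this equality with $K$ replaced by an arbitrary finite continuous
quotient $Q$ of $\hat L$. This amounts to extending to $H$ every cocycle $c:L\to\Q_pQ$. After multiplying $c$
by a power of $p$, we may assume that it takes its values in $\Z_pQ$. It then defines a homomorphism from $L$
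to the pro-$p$ group $\Z_pQ\rtimes Q$. This homomorphism extends to $\hat L$, and its composition with
$H\to\hat L$ gives the desired cocycle.
\qed

\p
{\bf Lemma 5.3.} {\it If $u,v\in L$ do not commute, then there is a cocycle $c:L\to\UU L$ such that
$(1-u)^{-1}c(u)\ne(1-v)^{-1}c(v)$.}

\p
{\bf Proof.} The pairs $(c,m)$ such that $c$ is a cocycle of $L$, $c(u)=(1-u)m$ and $c(v)=(1-v)m$ form the
kernel of a matrix $A$ over $\Z L$. Let $Q$ be a quotient of $L$ in which $u$ has infinite order, and take the
coefficients in $\UU Q$. Then $m$ is determined by $c$. So every cocycle belongs to such a pair if and only if
$\nul_Q(A)=\nul_Q(J)$.

\p
Suppose that the lemma fails, so that $\nul_L(A)=\nul_L(J)$. Since $L$ is a limit group, Theorem 2.1 applies
to a sequence of free quotients of $L$. Nullities over free groups are integers \cite{Lin}. Hence there is a
free quotient $F$ such that $\nul_F(A)=\nul_F(J)$ and in which the images $a,b$ of $u,v$ do not commute.

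\p
The Fox derivatives $\partial_j:F\to\Z F$ with respect to a basis of $F$ are cocycles, and they pull back to
$L$. So there are elements $m_j\in\UU F$ such that $\partial_jw=(1-w)m_j$ for $w=a,b$, hence for all
$w\in\langle a,b\rangle$. The group $\langle a,b\rangle$ is not amenable, so, by Kesten's criterion,
\[
\Delta=(1-a)^*(1-a)+(1-b)^*(1-b)
\]
is invertible in $\NN F$. Since $\Delta m_j\in\Z F$, we get $m_j\in\NN F\subset\ell^2F$. Thus
$\sum_j\|\partial_jw\|_2^2$ is bounded on $\langle a,b\rangle$. But this sum is the word length of $w$, which
is unbounded.
\qed

\p
{\bf Proof of Lemma 4.3.} Set $h=d_1\cdots d_k$ and $q_i=d_1\cdots d_i$, and choose
$w_i\in D_i\setminus\{1\}$ for each $i$. Since $D_1\ne D_2$, the elements $w_1$ and $w_2$ do not commute. By
Lemma 5.3, there is a cocycle $c:L\to\UU L$ for which the elements
\[
m_i=(1-w_i)^{-1}c(w_i)\in\UU L
\]
satisfy $m_1\ne m_2$. The group
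\[
H=\langle L,t_1,\dots,t_k\mid t_iw_i=w_it_i\text{ for all }i,\ t_1\cdots t_k=h\rangle
\]
maps to $\hat L$ by $t_i\mapsto d_i$. Let $K$ be its image, and extend $c$ to a cocycle $H\to\UU K$ by means of
Lemma 5.2.

\p
The equality $c(t_iw_i)=c(w_it_i)$ gives
\[
(1-w_i)c(t_i)=(1-d_i)c(w_i)=(1-w_i)(1-d_i)m_i\,,
\]
so $c(t_i)=(1-d_i)m_i$. The equality $c(t_1\cdots t_k)=c(h)$ then becomes
\[
\big(m_1-hm_k-c(h)\big)+\sum_{i=1}^{k-1}q_i(m_{i+1}-m_i)=0\,.
\]
All the expressions in parentheses lie in $\UU L$, and $m_2-m_1\ne0$. By Lemma 5.1, the coset $q_1L$ must be
equal to $L$ or to $q_jL$ for some $2\le j\le k-1$. In the first case $d_1\in L$, and in the second case
$d_2\cdots d_j\in L$.
\qed


\end{document}
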